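# Treewidth is NP-complete on graphs excluding a fixed minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that computing the treewidth is NP-hard on graphs that become toroidal after the deletion of 70 vertices, and hence on $K_{78}$-minor-free graphs. It has been open whether treewidth is NP-hard on any proper minor-closed class. The same reduction shows that, for every $h\ge 78$, it is NP-hard to approximate the treewidth of $K_h$-minor-free graphs within an additive error of $\lfloor (h-78)/11\rfloor$.

## 1 Introduction

Let $G$ be a graph and let $\mathrm{tw}(G)$ denote its treewidth. Deciding whether $\mathrm{tw}(G)\le k$ is NP-complete [1]. The standard exact method is the dynamic programming algorithm of Bouchitté and Todinca [6], which runs over the potential maximal cliques of $G$. Grigoriev, Kobayashi, Tamaki and van der Zanden [9] generate these cliques with polynomial delay in triconnected planar graphs, and obtain a planar treewidth algorithm whose running time is linear in their number. They ask how much planarity helps in computing treewidth, and they record the question whether their generation result carries over to the torus.

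Algorithms that exploit planarity often extend to surfaces, and from there to every class that excludes a fixed minor. This has happened for the approximation of treewidth. The Ratcatcher algorithm of Seymour and Thomas [15] gives a $1.5$-approximation on planar graphs, and Feige, Hajiaghayi and Lee [8] give a constant-factor approximation on $H$-minor-free graphs for every fixed $H$. On general graphs, Bonnet [4, 5] has shown that every constant factor is NP-hard to achieve.

The known hardness results for exact treewidth do not reach these classes. Bodlaender and Thilikos [3] proved NP-completeness for graphs of maximum degree nine, and Bodlaender et al. [2] for cubic graphs. The latter authors point out that no NP-hardness proof is known for $H$-minor-free graphs, for any fixed $H$. Pathwidth [14] and treedepth [12] are hard already on planar graphs, but these proofs have not been transferred to treewidth.

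In this paper, we resolve the question for minor-closed classes: **treewidth is NP-complete on $K_{78}$-minor-free graphs.** Our instances become toroidal when 70 given vertices are deleted. More generally, if $11r+70$ such vertices are allowed, then it is NP-hard to distinguish $\mathrm{tw}(G)\le k$ from $\mathrm{tw}(G)>k+r$. Thus, unless P = NP, no polynomial time treewidth algorithm for planar or toroidal graphs can be extended to all proper minor-closed classes, whether or not it uses potential maximal cliques. Our reduction needs the extra vertices, so it does not decide the planar case itself.

The result may look unlikely at first, since deleting a set $Z$ of 70 vertices lowers the treewidth by at most 70. A tree-decomposition can disregard the edges at $Z$ by keeping all of $Z$ in its bags. To start doing so, however, it needs one bag with $|Z|$ free places. We arrange that, along a long stretch of every narrow decomposition, no bag has that many free places. On this stretch, every neighbor of $Z$ that has entered a bag must stay there, however many such neighbors accumulate. We use this effect to store the count kept by a small verification program. A truth assignment is chosen before the stretch begins, and the stretch can be traversed only if the program accepts it.

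Several of our tools are familiar. Forcing a linear sweep between two large cliques goes back to Arnborg, Corneil and Proskurowski [1]. We work with line graphs, whose bags correspond to edge cuts, as in Harvey and Wood [10]. The replacement of cliques by grids is in the spirit of [2, 14], and our intermediate orientation problem is a form of the constraint graph satisfiability of Hearn and Demaine [11].

## 2 Preliminaries

**Graphs.** All graphs are finite and simple. A graph is *toroidal* if it can be embedded in the torus. Toroidal graphs are closed under taking minors, and $K_8$ is not toroidal. Hence, if $G-Z$ is toroidal, then $G$ has no $K_{|Z|+8}$ minor.

**Tree-decompositions.** A *tree-decomposition* of $G$ is a tree $\mathcal T$ with a *bag* $B_x\subseteq V(G)$ for each $x\in V(\mathcal T)$, such that every edge of $G$ lies in a bag and the bags containing any given vertex form a non-empty subtree. The treewidth is the least possible size of a largest bag, minus one. We use three standard facts:

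- Every clique is contained in a bag.
- The bags that meet a connected vertex set form a subtree.
- For an edge $xy$ of $\mathcal T$, the set $B_x\cap B_y$ separates the vertices that occur only on one side of $xy$ from those that occur only on the other.

**Planar satisfiability.** Call a CNF formula *restricted* if its variable-clause incidence graph is planar, every clause has at most three literals, and every variable occurs in exactly three clauses, twice with one sign and once with the other. We need the following two results.

**Proposition 1** (Lichtenstein [13], Dahlhaus et al. [7]). *Deciding whether a restricted formula is satisfiable is NP-complete.*

**Proposition 2** (Valiant [17], Tamassia and Tollis [16]). *Given a planar graph of maximum degree at most four, one can find in polynomial time a subdivision of it that is a subgraph of a $q\times q$ grid, where $q$ is polynomial in the size of the graph.*

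**Networks.** Most of our reasoning concerns edge cuts in an auxiliary graph.

**Definition 3.** A *network* $\Gamma$ is a graph with two distinguished vertices $s,t$ and a distinguished set of *anchored* edges. We call its vertices *nodes* and its edges *wires*.

For an integer $c$, the graph $G_c(\Gamma)$ is obtained from the line graph of $\Gamma$ by adding a clique $Z$ of $c$ new vertices, each adjacent to all anchored wires and to all wires at $t$.

For a node set $X$, let $\delta(X)$ be the set of wires with exactly one end in $X$. Let $\delta^*(X)$ consist of $\delta(X)$ and the anchored wires with at least one end in $X$.

The next lemma turns a tree-decomposition of $G_c(\Gamma)$ into a sweep of $\Gamma$ from $s$ to $t$. The index $i_0$ marks the moment from which the bags contain $Z$.

**Lemma 4.** *Suppose $G_c(\Gamma)$ has a tree-decomposition with bags of size at most $k$. Then there are node sets $\{s\}=X_0\subseteq X_1\subseteq\dots\subseteq X_m=V(\Gamma)\setminus\{t\}$ and an index $i_0\in\{1,\dots,m\}$ such that:*

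1. *$|\delta(X_{i-1})\cup\delta(X_i)|\le k$ for all $i$, and $|\delta(X_{i-1})\cup\delta(X_i)|\le k-c$ for $i\ge i_0$;*
2. *$|\delta^*(X_{i-1})\cup\delta^*(X_i)|\le k$ for $i<i_0$;*
3. *$|\delta^*(X_{i_0-1})|\le k-c$.*

*Proof.* For each node $v$, choose $y_v\in V(\mathcal T)$ whose bag contains all wires at $v$. Choose $y_t$ so that its bag also contains $Z$. Let $x_1,\dots,x_m$ be the path of $\mathcal T$ from $y_s$ to $y_t$, with bags $B_1,\dots,B_m$, and let $x_{\tau(v)}$ be the vertex of this path closest to $y_v$. Put
$$X_i=\{s\}\cup\{v\notin\{s,t\} : \tau(v)\le i\}.$$

If a wire $uv$ belongs to $\delta(X_{i-1})\cup\delta(X_i)$, then $x_i$ lies on the path of $\mathcal T$ between $y_u$ and $y_v$, so the wire belongs to $B_i$. Let $i_0$ be the least index with $Z\subseteq B_{i_0}$. As $Z\subseteq B_m$, we have $Z\subseteq B_i$ for all $i\ge i_0$. This proves item 1.

We have $\delta^*(X_0)\subseteq B_1$. If $i_0>1$, choose $z\in Z\setminus B_{i_0-1}$. All bags containing $z$ lie in the component of $\mathcal T-x_{i_0-1}$ that contains $x_{i_0}$. An anchored wire at a node $u$ with $\tau(u)<i_0$ shares a bag with $z$, so it belongs to all of $B_{\tau(u)},\dots,B_{i_0}$. Therefore $\delta^*(X_i)\subseteq B_i\cap B_{i+1}$ for $1\le i<i_0$. Items 2 and 3 follow. ∎

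The graph $G_c(\Gamma)$ has a large clique for each node of large degree. These cliques can be replaced by grids.

**Lemma 5.** *Let $\Gamma$ be a network embedded in the torus, and let $k\le k'$ be integers such that every node has degree less than $k$. In time polynomial in $|V(\Gamma)|$, $c$ and $k'$, one can construct a graph $G\supseteq Z$ and an embedding of $G-Z$ in the torus such that:*

1. *if $\mathrm{tw}(G_c(\Gamma))<k$, then $\mathrm{tw}(G)<k$;*
2. *if $\mathrm{tw}(G)<k'$, then $\mathrm{tw}(G_c(\Gamma))<k'$.*

*Proof.* Start with the vertices of $G_c(\Gamma)$ and the edges incident to $Z$. For each node $v$, with wires $e_1,\dots,e_d$ in rotation order, add a grid with $d$ rows and $k'+1$ columns whose first column is $e_1,\dots,e_d$ and whose other vertices are new. Place each wire at its own midpoint, and draw the grid of $v$ in a disc around $v$ that has $e_1,\dots,e_d$ on its boundary. This embeds $G-Z$ in the torus.

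The grid of $v$ has a path-decomposition with bags of size at most $d+1\le k$ whose first bag contains its first column. Attaching this to a bag that contains $e_1,\dots,e_d$, for every $v$, proves item 1.

For item 2, let $P_e$ be the union of the two rows that contain the wire $e$. These sets are connected and pairwise disjoint. In a tree-decomposition of $G$ with bags of size at most $k'$, replace every vertex of $P_e$ by $e$. If $e$ and $f$ share a node, then $P_e$ and $P_f$ are joined by $k'+1$ disjoint paths, one in each column of the grid of that node. No set of at most $k'$ vertices separates them, so some bag meets both. Hence we obtain a tree-decomposition of $G_c(\Gamma)$. ∎

## 3 Encoding satisfiability by counter programs

In this section, we rewrite satisfiability in a form that can be checked during a sweep.

**Definition 6.** A *program* on Boolean variables $z_1,\dots,z_n$ is a sequence of instructions of three kinds. Under a truth assignment, they act on a counter that starts at zero.

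- $\mathrm{read}(\ell)$, for a literal $\ell$, adds one to the counter if $\ell$ is false.
- $\mathrm{refund}$ subtracts one from the counter.
- $\mathrm{check}(\theta)$, for an integer $0\le\theta\le10$, *fails* if the counter exceeds $\theta$.

An assignment is *accepted* if no check fails. It is *strongly accepted* if, in addition, the counter never exceeds 10. A program is *admissible* if the following conditions hold.

- **(P1)** It can be cut into a first and a second part such that, within each part, the positive literals are read in non-increasing order of their indices, and so are the negative literals.
- **(P2)** Under every assignment, the counter is non-negative as long as no check has failed.

Condition (P1) will give the embedding in the torus. Condition (P2) will ensure that the bags never have room for $Z$.

We pass through an orientation problem. An *orientation instance* is a graph in which each vertex $v$ has a positive integer *demand* $d(v)$ and a positive integer *weight* $\omega(v,e)$ for each incident edge $e$, where $d(v)\le\sum_e\omega(v,e)\le4$. It is *feasible* if the edges can be oriented so that, at every vertex, the total weight of the entering edges is at least the demand.

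The instance is *helical* if, for some $q\ge2$, its vertices are integers in $\{1,\dots,2q^2\}$ and every edge is either a *short* edge $\{i,i+1\}$ or a *long* edge $\{2i,2i+2q-1\}$. In a helical instance, every edge has an odd and an even end, and every vertex has at most one long edge.

**Lemma 7.** *Given a restricted formula, one can construct in polynomial time a helical orientation instance that is feasible if and only if the formula is satisfiable.*

*Proof.* Take the incidence graph of the formula. A clause has demand 1 and weight 1 on each edge. A variable has demand 2, weight 2 on the edge of its literal that occurs once, and weight 1 on its other two edges. The demand of a variable is met exactly when the edges leaving it do not include both signs. So the instance is feasible if and only if the formula is satisfiable.

Subdividing an edge with a vertex of demand 1 and weights $1,1$ preserves feasibility in both directions, since at most one end of the original edge can then receive it. By Proposition 2, we may therefore assume that the instance is a subgraph of the $q\times q$ grid, of maximum degree three.

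Number the grid points $1,\dots,q^2$, row by row. At point $i$, attach the edges going left or up to the vertex $2i-1$, and the edges going right or down to the vertex $2i$. If both vertices receive edges, join them by an edge. In that case one of them has received only one edge, and we treat it as a subdivision vertex. Horizontal edges become short, and vertical edges become long. ∎

**Lemma 8.** *Given a restricted formula, one can construct in polynomial time an admissible program such that:*

1. *if the formula is satisfiable, then some assignment is strongly accepted;*
2. *if some assignment is accepted, then the formula is satisfiable.*

*Proof.* Take the helical instance of Lemma 7. Introduce one variable for each short edge, and two variables for each vertex that has a long edge. List them in the order in which their owners occur in the sequence $1,\{1,2\},2,\{2,3\},3,\dots$, and name them $z_n,z_{n-1},\dots,z_1$ in this order.

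An odd vertex uses positive literals and an even vertex uses negative literals. For a short edge $e$ at $v$, let $\ell(v,e)$ be the literal of the variable of $e$ that $v$ uses. Thus the two ends of $e$ have complementary literals. For a long edge $e$ at $v$, let $\ell(v,e)$ and $\ell'(v,e)$ be the literals of the first and second variable of $v$.

Let $L_v$ be the following list, sorted in the order of the variables. For each short edge $e$ at $v$, it contains $\omega(v,e)$ copies of $\ell(v,e)$. If $v$ has a long edge $e$, it also contains $\omega(v,e)+3$ copies of $\ell(v,e)$ and 3 copies of $\ell'(v,e)$. Put $d'(v)=d(v)+3$ if $v$ has a long edge, and $d'(v)=d(v)$ otherwise. We have $d'(v)\le|L_v|\le10$.

The first part of the program runs the following test for each vertex $v$, in increasing order.

> Read the literals of $L_v$. Execute $\mathrm{check}(|L_v|-d'(v))$. Read the negations of the literals of $L_v$, in the same order. Execute $|L_v|$ refunds.

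The second part runs the following test for each long edge $e=\{u,v\}$, in increasing order.

> Read $\neg\ell(u,e)$ and $\neg\ell(v,e)$. Execute $\mathrm{check}(1)$. Read $\neg\ell'(u,e)$ and $\neg\ell'(v,e)$. Execute $\mathrm{check}(2)$. Execute two refunds.

Condition (P1) holds in the first part because the variables of $L_v$ come no later than those of the next list. In the second part, the positive literals belong to the even ends of the long edges and the negative literals to the odd ends, and both sequences of ends are increasing.

We verify (P2). Every vertex test reads exactly $|L_v|$ false literals before its refunds. So the counter is non-negative throughout the first part and is zero between its tests. In particular, the check for $v$ succeeds if and only if $L_v$ has at least $d'(v)$ true entries.

Suppose that $v$ has a long edge $e$ and its check succeeds. The short edges at $v$ contribute at most $3<d'(v)$ entries, so at least one of $\ell(v,e),\ell'(v,e)$ is true. Hence, if no check of the first part fails, every edge test reads at least two false literals before its two refunds. This proves (P2).

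Given a feasible orientation, make $\ell(v,e)$ true exactly when $e$ enters $v$, and give $\ell'(v,e)$ the opposite value. This assignment is strongly accepted.

Conversely, take an accepted assignment. For a long edge $e=\{u,v\}$, the first check of its test shows that $\ell(u,e)$ and $\ell(v,e)$ are not both true. The second check shows that exactly one of $\ell(v,e),\ell'(v,e)$ is true, and likewise for $u$. So no edge, short or long, has true literals $\ell$ at both ends, and the check for each vertex $v$ says that
$$\sum_{e\,:\,\ell(v,e)\text{ is true}}\omega(v,e)\ \ge\ d(v).$$
Orient $e$ towards $v$ whenever $\ell(v,e)$ is true, and orient the remaining edges arbitrarily. This orientation is feasible. ∎

## 4 Constructing a toroidal network from a program

Fix an integer $r\ge0$ and an admissible program on $z_1,\dots,z_n$. The network consists of three long grids of varying height. Two of them, $A$ and $B$, start at $s$ and merge into the third, $F$, which ends at $t$. The order in which a sweep advances in $A$ and $B$ chooses an assignment, and advancing in $F$ runs the program.

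**Parameters.** Put
$$g=r+6,\qquad c=11g+4,\qquad \lambda=4gn+12g,\qquad w_j=\lambda-(2j-1)g\quad(1\le j\le n).$$
Thus $c=11r+70$ and $w_j\ge w_n=2gn+13g$. Two more parameters, $H$ and $D$, are fixed at the end of the construction.

**Corridors.** A *slab* of height $h$ is a grid with $h$ rows and $D$ columns. We write $h(\sigma)$ for the height of a slab $\sigma$. A *corridor* is a sequence of slabs, drawn from left to right. Two consecutive slabs $\sigma,\sigma'$ are joined by $\min\{h(\sigma),h(\sigma')\}$ wires, which continue the rows of $\sigma$ into those of $\sigma'$, starting from the top.

We build a corridor from an initial slab by operations, each of which appends one slab.

- *Widen* appends a slab whose height is larger by one.
- *Narrow* appends a slab whose height is smaller by one.
- *Tap* declares a *port* on the current last slab and appends a slab of the same height.
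- *Peel* declares a port on the current last slab and appends a slab whose height is smaller by one.

A port is the top or the bottom node of the last column of its slab. Each slab has at most one port, and each port receives one additional wire.

**Switches.** For each read instruction, create a node, called a *switch*. If the instruction reads $z_j$ or $\neg z_j$, the switch has *index* $j$ and *weight* $w_j$, and it is *positive* or *negative*, respectively. Let $W$ be the total weight of the switches.

**The corridors $A$ and $B$.** Both start with a slab of height $H$. Corridor $A$ serves the positive switches and corridor $B$ the negative ones. Each is built in *stages* $j=1,\dots,n$, and stage $j$ consists of the following.

1. Widen $g$ times.
2. For each switch of index $j$ served by this corridor, in the reverse of program order, peel $w_j$ times and join each new port to the switch by a wire. These wires are the *inlets* of the switch.

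After stage $n$, corridor $A$ is widened another $\lambda-2gn-10g-4$ times. The node $s$ is joined to every node in the first columns of $A$ and $B$.

**The corridor $F$.** The height of its initial slab is the sum of the final heights of $A$ and $B$. Its rows are joined by wires, from top to bottom, to the rows of the last slab of $A$ and then to those of the last slab of $B$. We go through the program in order.

- For a read whose switch has weight $w$, peel $w-g$ times and join each new port to the switch by a path of two anchored wires through a new node. These paths are the *long outlets* of the switch. Then tap $g$ times and join each new port to the switch by a single anchored wire. These are its *short outlets*.
- For a refund, narrow $g$ times.
- For $\mathrm{check}(\theta)$, widen $(10-\theta)g$ times and then narrow $(10-\theta)g$ times. The slab that is last just after the widening is the *summit* of the check.

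Finally, narrow $3W+c$ times and join $t$ to every node in the last column. A switch of weight $w$ now has $w$ inlets and $w$ outlets. Only the wires of outlets are anchored. The sides of the ports are as follows.

| switch | inlets | outlets |
|---|---|---|
| positive, first part | top of $A$ | top of $F$ |
| negative, first part | bottom of $B$ | bottom of $F$ |
| positive, second part | bottom of $A$ | bottom of $F$ |
| negative, second part | top of $B$ | top of $F$ |

Let $U$ be the total number of operations in the three corridors. It does not depend on $H$ or $D$. Put
$$H=3U+\lambda+r+1,\qquad K=2H+\lambda,\qquad D=K+r+1,\qquad \beta=K-10g-4 .$$
This completes the network $\Gamma$. Its size is polynomial in the size of the program. Every slab of $A$ and $B$ has height at least $H-U$, every slab of $F$ has height at least $2H-U$, and
$$3(H-U)>K+r,\qquad K+r-c=\beta-6. \tag{1}$$

**Proposition 9.** *The network $\Gamma$ is toroidal, and an embedding can be found in polynomial time.*

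*Proof.* Draw $s$, the corridors and $t$ in the plane from left to right, with $A$ above $B$. The bottom of $A$ and the top of $B$ lie on an inner face. The other four sides lie on the outer face. By (P1), on each side of $A$ and $B$ the switches occur from left to right in the reverse of program order. On each side of $F$ they occur in program order, with the first part before the second.

The positive switches of the first part can therefore be drawn, with their inlets and outlets, as nested arches above $A$ and $F$. The negative ones are drawn in the same way below $B$ and $F$. The ports of $F$ that belong to the second part remain on the outer face.

Walk around the inner face, keeping it on the right. We meet the positive switches of the second part in reverse order along the bottom of $A$, and then the negative ones in program order along the top of $B$. Now walk around the outer face, keeping it on the left. We meet the negative switches in program order along the top of $F$, and then the positive ones in reverse order along the bottom of $F$. The two cyclic orders agree. So the switches of the second part can be drawn side by side along an orientable handle that joins the two faces. ∎

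We next record how the cut sizes vary along the corridors. For a slab $\sigma$ of $A$ or $B$, let $p(\sigma)$ be the number of widen operations in its corridor up to and including the creation of $\sigma$. We also treat $s$ as a slab with $h(s)=H$ and $p(s)=0$. Each peel trades a row for an inlet, so
$$h(\sigma)+(\text{number of inlets on earlier slabs of the same corridor})=H+p(\sigma). \tag{2}$$

Let $C$ be a set of switches. For a slab $\sigma$ of $F$, define
$$\mathrm{load}_C(\sigma)=h(\sigma)+W+a(\sigma)+b_C(\sigma).$$
Here $a(\sigma)$ counts the long outlets on earlier slabs, and $b_C(\sigma)$ counts the short outlets on earlier slabs that belong to switches outside $C$. The *$C$-counter* is the counter obtained by running the program so that a read adds one exactly when its switch is outside $C$.

**Proposition 10.** *The first slab of $F$ has load $\beta$. After each instruction, the current last slab has load $\beta+g\gamma$, where $\gamma$ is the value of the $C$-counter. During a read or a refund, the load changes monotonically. During $\mathrm{check}(\theta)$, it rises to $K-4+g(\gamma-\theta)$ at the summit and then falls back.*

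*Proof.* By (2), the height of the first slab of $F$ plus $W$ equals $2H+2gn+(\lambda-2gn-10g-4)=\beta$. A peel leaves the load unchanged. A tap raises it by one if its switch is outside $C$, and otherwise leaves it unchanged. Widening and narrowing change it by $+1$ and $-1$. The summit has load $\beta+g\gamma+(10-\theta)g=K-4+g(\gamma-\theta)$. ∎

Every node of $\Gamma$ has degree less than $K$. Indeed, $s$ has degree $2H$, a switch has degree at most $2\lambda$, and $t$ has degree at most $\beta-3W-c$.

## 5 Hardness of treewidth on minor-free graphs

We first turn an assignment into a decomposition.

**Lemma 11.** *If some assignment is strongly accepted, then $\mathrm{tw}(G_c(\Gamma))<K$.*

*Proof.* We add nodes one at a time to an initially empty set $X$. When a node $v$ is added, we form the bag $\delta^*(X)\cup\delta(\{v\})$, using the set $X$ before the addition. When all corridor nodes have been added, we form a last bag that consists of $\delta^*(X)$, all wires at nodes outside $X$, and $Z$.

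A wire enters the bags when its first end is added. It stays until its second end is added, or until the last bag if it is anchored or its second end is never added. So these bags form a path-decomposition of $G_c(\Gamma)$. It remains to choose the order.

We begin with $s$, whose bag has size $2H$. In a corridor, we add the nodes column by column, from top to bottom. While we are in a slab $\sigma$, the bag contains at most $h(\sigma)+1$ horizontal wires of that corridor, two vertical wires, and the wire at the port of $\sigma$. This is at most $h(\sigma)+4$ wires, not counting inlets and outlets of other slabs. When we pause in a corridor, we do so after the first column of a slab $\sigma$, where exactly $h(\sigma)$ wires of the corridor are cut.

For $j=1,\dots,n$, do the following. Suppose $z_j$ is true; otherwise exchange the roles of $A$ and $B$.

1. Advance in $A$ to the last slab created in stage $j$.
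2. Add the positive switches of index $j$.
3. Advance in $B$ to the last slab created in stage $j$.

Then finish $A$ and $B$.

When a switch is added, its $w_j$ inlets are in $\delta^*(X)$, and afterwards they are replaced by the $w_j$ wires that begin its outlets. So adding a switch leaves $|\delta^*(X)|$ unchanged. By (2), the bags formed while advancing have size at most $\beta+4\le K$. In step 2, one corridor has been widened $jg$ times and the other $(j-1)g$ times. The bag of a switch therefore has size
$$2H+(2j-1)g+w_j=K.$$

The set $C$ of switches added so far consists of those whose literal is true, so the $C$-counter is the counter of the assignment. Now advance through $F$. While we are in a slab $\sigma$, the bag has size at most $\mathrm{load}_C(\sigma)+4$. The counter never exceeds 10 and no check fails, so Proposition 10 shows that every load is at most $K-4$.

The last bag contains only wires at $t$, inlets, wires of outlets, and $Z$. Its size is at most $(\beta-3W-c)+W+2W+c\le K$. ∎

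The converse is shown in several steps. We start by showing that a small cut crosses the corridors in an orderly way.

There are two *routes*. The first is the sequence consisting of $s$, the slabs of $A$, the slabs of $F$, and $t$. The second has $B$ in place of $A$. Given a coloring of the nodes, a *sampling* chooses a monochromatic column in each slab, called its *sample*. The nodes $s$ and $t$ are their own samples. Two consecutive samples on a route are joined by horizontal *connecting paths*, one for each row that continues from one to the other. All connecting paths are pairwise wire-disjoint.

**Lemma 12.** *Suppose the nodes are colored so that $s$ and $t$ have different colors and at most $K+r$ wires join nodes of different colors. Then a sampling exists. For every sampling, the color of the samples changes exactly once along each route.*

*Proof.* Each slab has $D>K+r$ columns, so it has a monochromatic column. If two consecutive samples have different colors, each of their connecting paths contains a bichromatic wire. A pair of consecutive samples that belongs to one route has at least $H-U$ connecting paths. A pair that belongs to both routes has at least $2(H-U)$. By (1), the two routes together have at most two changes, and each has at least one. ∎

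From now on, suppose that $\mathrm{tw}(G_c(\Gamma))<K+r$. Let $X_0,\dots,X_m$ and $i_0$ be given by Lemma 4 with $k=K+r$.

In *step* $i$, where $1\le i\le m$, we color the nodes of $X_{i-1}$ *old*, those of $X_i\setminus X_{i-1}$ *new*, and the rest *future*. The bichromatic wires are exactly those of $\delta(X_{i-1})\cup\delta(X_i)$, so Lemma 12 applies.

A node set *passes* a slab if it contains one of its columns. For step $i$, fix a sampling that uses an old column in every slab passed by $X_{i-1}$. The sample of any other slab is not old. By Lemma 12, the slabs passed by $X_{i-1}$ form an initial segment of each route, and the samples of all other slabs are future.

The *front* of step $i$ on a route is the last slab of the route passed by $X_{i-1}$, or $s$ if there is none. Fronts never move backwards. Step $i$ is *early* if $X_{i-1}$ passes no slab of $F$. Otherwise it is *late*, and its two fronts are the same slab of $F$.

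**Lemma 13.** *Every slab of $F$, except possibly the last, is the front of some step.*

*Proof.* The set $X_0$ passes no slab and $X_m$ passes all of them. So it suffices to show that, on each route, $X_i$ passes at most one slab that $X_{i-1}$ does not.

Suppose that $X_{i-1}$ passes neither of two slabs $\sigma,\sigma'$, where $\sigma$ precedes $\sigma'$ on a route, and that $X_i$ passes $\sigma'$. The sample of $\sigma$ is future, so it is disjoint from $X_i$, while $\sigma'$ has a column inside $X_i$. Color the nodes by membership in $X_i$ and take a sampling that uses these two columns. The color changes three times along the route, contrary to Lemma 12. ∎

Fix a step, and consider a port that is not on a front. Its *lead* is the horizontal path in its slab from the sample to the port. An inlet or outlet together with its lead is an *extended* inlet or outlet. The far end of an extended inlet or outlet is old if its slab precedes the front, and future if its slab follows the front.

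A lead runs to the right of its own sample, and the connecting paths that leave a front use no wire to the right of the next sample. Hence the extended inlets, the extended outlets, and the connecting paths that leave the fronts are pairwise wire-disjoint. At least $h(\sigma)-1$ connecting paths leave a front $\sigma$, and each of them joins an old node to a future node.

The next lemma shows that the early steps choose a consistent set of literals.

**Lemma 14.** *A positive and a negative switch of the same index cannot both be new in early steps.*

*Proof.* Consider an early step with fronts $\sigma_A,\sigma_B$. For a switch $N$ of weight $w$, let $\pi(N)\le w$ be the number of its inlets on slabs that precede the front of its corridor. All extended outlets end in future nodes.

If $N$ is future, then $\pi(N)$ of its extended inlets contain a bichromatic wire. If $N$ is not future, then all $w$ of its extended outlets do. In both cases $N$ accounts for at least $\pi(N)$ bichromatic wires. If $N$ is new, then all of its extended inlets and outlets contain a bichromatic wire. At most one of its inlets is on a front, so in this case $N$ accounts for at least $2w-1$.

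Suppose a switch $N$ of index $j$ is new in this step. Adding the connecting paths that leave the two fronts and using (2), we obtain
$$K+r\ \ge\ 2H+p(\sigma_A)+p(\sigma_B)+2w_j-\pi(N)-3. \tag{3}$$

Let $\sigma$ be the front of the corridor that serves $N$. If $p(\sigma)<jg$, then $\sigma$ precedes all inlets of $N$, so $\pi(N)=0$. The right-hand side of (3) is then at least $2H+2w_n-3=K+14g-3>K+r$. Hence $p(\sigma)\ge jg$.

Now suppose that a positive and a negative switch of index $j$ are both new in early steps. Fronts never move backwards, so in the later of these steps both $p(\sigma_A)$ and $p(\sigma_B)$ are at least $jg$. Since $\pi(N)\le w_j$, inequality (3) gives
$$K+r\ge 2H+2jg+w_j-3=K+g-3=K+r+3,$$
a contradiction. ∎

In late steps, the anchored wires come into play.

**Lemma 15.** *Let step $i$ be late, with front $\sigma$, and let $C$ be the set of switches in $X_{i-1}$.*

1. *If $\sigma$ is the first slab of $F$, then $|\delta(X_{i-1})|\ge\beta-2$.*
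2. *$|\delta^*(X_{i-1})|\ge\mathrm{load}_C(\sigma)-1$.*
3. *If some switch is new in step $i$, then $|\delta^*(X_{i-1})\cup\delta^*(X_i)|\ge\mathrm{load}_C(\sigma)-1+w_n-g$.*

*Proof.* The connecting paths that leave $\sigma$ contain at least $h(\sigma)-1$ wires of $\delta(X_{i-1})$. All extended inlets have old far ends.

For item 1, all outlets except possibly one on $\sigma$ extend to future nodes. Pair the inlets of each switch with its outlets. This gives at least $W-1$ further wire-disjoint paths from old nodes to future nodes. By Proposition 10, $h(\sigma)+W=\beta$, and the bound follows.

For item 2, we find the following further wires of $\delta^*(X_{i-1})$.

- For a switch in $C$ of weight $w$, take the $w$ anchored wires at the switch.
- For a switch outside $C$ of weight $w$, take a wire of $\delta(X_{i-1})$ on each of its $w$ extended inlets.
- Consider an outlet counted by $a(\sigma)$ or $b_C(\sigma)$. Its lead starts at an old node. If its port is not old, take a wire of $\delta(X_{i-1})$ on the lead. If its port is old, take the anchored wire at the port.

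These wires are distinct. In particular, a long outlet has different wires at its switch and at its port, and the short outlets of switches in $C$ are taken only under the first item. Their number is $W+a(\sigma)+b_C(\sigma)$, which proves item 2.

For item 3, let $N$ be a new switch of weight $w$. The $w-g\ge w_n-g$ wires at $N$ on its long outlets belong to $\delta^*(X_i)$. None of them was taken above, because $N\notin C$. ∎

**Lemma 16.** *If $\mathrm{tw}(G_c(\Gamma))<K+r$, then some assignment is accepted.*

*Proof.* Let $i_1$ be the first late step. By Lemma 13, its front is the first slab of $F$. Let $C$ be the set of switches in $X_{i_1-1}$. Each of them was new in an early step.

Make $z_j$ true if $C$ contains a positive switch of index $j$, and false otherwise. By Lemma 14, every switch in $C$ has a true literal. So the $C$-counter is always at least the counter of this assignment.

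Suppose some check fails under this assignment, and let $\sigma^*$ be the summit of the first one that does. By (P2) and Proposition 10,
$$\mathrm{load}_C(\sigma)\ge\beta\ \text{ for all slabs $\sigma$ of $F$ up to $\sigma^*$},\qquad \mathrm{load}_C(\sigma^*)\ge K-4+g=K+r+2. \tag{4}$$
By Lemma 13, some step $i_2\ge i_1$ has front $\sigma^*$. We show by induction that, for $i_1\le i\le i_2$, we have $i<i_0$ and the set of switches in $X_{i-1}$ is $C$.

Let $i=i_1$. Lemma 15(1) gives $|\delta(X_{i-1})|\ge\beta-2$, which exceeds $K+r-c=\beta-6$. So $i<i_0$ by Lemma 4(1).

Now suppose the claim holds for some $i<i_2$. If a switch were new in step $i$, then Lemma 15(3) and (4) would give
$$|\delta^*(X_{i-1})\cup\delta^*(X_i)|\ \ge\ \beta-1+w_n-g\ =\ K+2gn+2g-5\ >\ K+r,$$
contrary to Lemma 4(2). So the set of switches in $X_i$ is again $C$. Lemma 15(2), applied to step $i+1$, and (4) give $|\delta^*(X_i)|\ge\beta-1>K+r-c$. By Lemma 4(3), we have $i+1\ne i_0$, and hence $i+1<i_0$. This completes the induction.

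For $i=i_2$, Lemma 15(2) and (4) give $|\delta^*(X_{i-1})|\ge K+r+1$. Since $i<i_0$, this contradicts Lemma 4(2). So no check fails. ∎

We can now state the main result.

**Theorem 17.** *Let $r\ge0$ be a fixed integer. Given a graph $G$, a set $Z$ of $11r+70$ of its vertices, an embedding of $G-Z$ in the torus, and an integer $k$, it is NP-hard to distinguish $\mathrm{tw}(G)\le k$ from $\mathrm{tw}(G)>k+r$.*

*Proof.* Given a restricted formula, construct the program of Lemma 8 and the network $\Gamma$ of Section 4, embedded as in Proposition 9. Apply Lemma 5 with the bounds $K$ and $K+r$ to obtain $G$ and $Z$, where $|Z|=c=11r+70$. Put $k=K-1$. All of this takes polynomial time.

If the formula is satisfiable, then some assignment is strongly accepted, and Lemmas 11 and 5 give $\mathrm{tw}(G)\le k$. If $\mathrm{tw}(G)\le k+r$, then Lemmas 5 and 16 give an accepted assignment, so the formula is satisfiable by Lemma 8. The theorem follows from Proposition 1. ∎

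**Corollary 18.** *For every fixed $h\ge78$, deciding whether a given $K_h$-minor-free graph has treewidth at most a given integer $k$ is NP-complete. Moreover, it is NP-hard to find an integer between $\mathrm{tw}(G)$ and $\mathrm{tw}(G)+\lfloor(h-78)/11\rfloor$ for a given $K_h$-minor-free graph $G$.*

*Proof.* Membership in NP is standard. Let $r=\lfloor(h-78)/11\rfloor$. The graphs of Theorem 17 have no $K_{11r+78}$ minor, and hence no $K_h$ minor. An integer in the stated range is at most $k+r$ in the first case of that theorem, and larger than $k+r$ in the second. ∎

## 6 Future work

We have made no attempt to minimize the constant 78, and it would be interesting to know the smallest $h$ for which treewidth is NP-hard on $K_h$-minor-free graphs. Our argument needs several vertices in $Z$, because $|Z|$ must exceed the number of free places that a sweep requires in order to move at all. It therefore says nothing about graphs that become planar after the deletion of a single vertex.

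The handle of the torus is used only to lead the second part of the program out of the face between $A$ and $B$. We do not know whether treewidth is NP-hard on graphs that become planar after the deletion of a bounded number of vertices.

The gap in Theorem 17 is linear in $|Z|$. Since $\mathrm{tw}(G-Z)\le\mathrm{tw}(G)\le\mathrm{tw}(G-Z)+|Z|$, a gap of $r\ge|Z|$ could be obtained only if treewidth were NP-hard on toroidal graphs themselves. For $K_h$-minor-free graphs in general, one may ask whether the hardness extends to additive errors that grow faster than linearly in $h$.
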